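\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{condition}[lemma]{Condition}
\newtheorem{example}[lemma]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\title{Optimal-order scheduling of acyclic job shops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A job shop is \emph{acyclic} if no job uses a machine twice; flow shops are the
standard example. Every schedule has length at least $L=\max(C,D)$, where $C$ is
the largest machine load and $D$ is the largest job length. In 1998 Feige and
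Scheideler found preemptive schedules of length $O(L\log\log L)$, and it has
remained open whether the extra factor is needed. We show that it is not: length
$C+O(\sqrt{CD}+D)$ is always enough. This gives a constant-factor approximation
algorithm for preemptive flow shops and acyclic job shops. Without preemption,
we show that the worst case is $\Theta(L\log L)$, improving both known bounds.
The proof resembles the renormalization of G\'acs for the clairvoyant demon
problem, with the recently proved Koml\'os bound in place of the probability
estimates.
\end{abstract}

\section{Introduction}

\subsection{The model}

A \emph{job shop} has finitely many machines and finitely many jobs. A job is a
finite sequence of \emph{operations}. An operation $o$ has a machine $M(o)$ and
a positive integer length $p_o$. The shop is \emph{acyclic} if the operations of
each job belong to distinct machines. It is a \emph{flow shop} if, in addition,
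all jobs visit the machines in the same order.

A \emph{preemptive schedule} gives each operation $o$ a set of $p_o$ time steps
$[t,t+1)$, $t=0,1,\dots$, subject to two rules. Two operations of the same
machine may not share a step, and an operation may start only after its
predecessor in the job has ended. The schedule is \emph{non-preemptive} if the
steps of each operation are consecutive. Its \emph{length} is the time at which
the last operation ends.

The \emph{congestion} $C$ is the largest total length of the operations of one
machine. The \emph{dilation} $D$ is the largest total length of the operations
of one job. No schedule is shorter than
\[
  L=\max(C,D).
\]
Leighton, Maggs and Rao~\cite{LMR} proved that an acyclic shop with operations
of unit length has a schedule of length $O(L)$. For arbitrary lengths, Feige and
Scheideler~\cite{FS} showed that this fails without preemption. With preemption
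they obtained $O(L\log\log L)$. To our knowledge this bound has not been
improved to $O(L)$, and no constant-factor approximation algorithm was known,
even for preemptive flow shops. We settle both questions.

\begin{theorem}[Main]\label{thm:main}
Every acyclic job shop has a preemptive schedule of length at most
\[
  C+O\bigl(\sqrt{CD}+D\bigr),
\]
and such a schedule can be found in polynomial time.
\end{theorem}

The implied constant is absolute, though large. Thus the optimum is always
$\Theta(L)$, and it is $(1+o(1))C$ when $D=o(C)$, whatever the number of jobs
and machines.

The proof has the following steps.
\begin{enumerate}
\item Replace the search for a schedule by a search for time \emph{windows},
one for each operation, that satisfy a packing condition
(Section~\ref{sec:walls}).
\item Give each operation a \emph{rank}, determined by its length, and define a
hierarchy of approximate schedules called \emph{plans}
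(Section~\ref{sec:plans}).
\item Refine a plan of one level into a plan of the next lower level by
delaying pieces of jobs (Section~\ref{sec:approx}). The delays are chosen by
vector balancing (Section~\ref{sec:balance}).
\item Charge the cost of each refinement to the operations, in amounts that
decrease geometrically as the level moves away from the rank. The total is then
independent of the number of levels (Lemma~\ref{lem:base} and
Section~\ref{sec:main-proof}).
\end{enumerate}

\subsection{Related scheduling problems}

The same windows determine the worst case without preemption.

\begin{theorem}\label{thm:nonpre}
The following hold for non-preemptive schedules of acyclic job shops.
\begin{enumerate}
\item[(a)] There is always a schedule of length $O(L\log 2P)$, where $P\le L$ is
the largest length of an operation.
\item[(b)] If the length of an operation depends only on its machine, there is
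a schedule of length $O(L)$.
\item[(c)] There are shops with arbitrarily large $L$ in which every schedule
has length at least $\frac1{64}L\log_2L$.
\end{enumerate}
The schedules in (a) and (b) can be found in polynomial time.
\end{theorem}

The corresponding bounds of~\cite{FS} are $O(L\log L\log\log L)$,
$O(L\log\log L)$ and $\Omega(L\log L/\log\log L)$. Part (b) describes
store-and-forward routing along simple paths when the links have different
speeds. The approximation ratio in (a) is close to the best possible:
Mastrolilli and Svensson~\cite{MS} exclude a ratio $O(\log^{1-\eps}L)$ unless NP
has quasi-polynomial Las Vegas algorithms.

Shops in which jobs may return to a machine are treated
in~\cite{SSW,GPSS,BKS}; see also the problem survey~\cite{SW}. For preemptive
shops of this kind on $m$ machines, Bansal, Kimbrel and Sviridenko~\cite{BKS}
obtain the ratio $O(\log m/\log\log m)$. We do not settle that more general
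problem.

A similar method appears in a third problem. G\'acs~\cite{Gacs} showed that, with
positive probability, two random walks on a large complete graph can be delayed
so that they never collide. Section~\ref{sec:renorm} compares our argument with his
proof. Within scheduling, the closest arguments are the frame refinements
of~\cite{LMR,FS} and their simplification by Rothvo\ss~\cite{Rothvoss}, all of
which choose delays by the Lov\'asz Local Lemma. We use instead the Koml\'os
bound, proved by Guo, Fang and Lu~\cite{GFL1}. Discrepancy bounds have been
applied to other scheduling problems, for example in~\cite{BRS}.

\subsection{Walls and holes}\label{sec:walls}

A long operation is a wall for the short operations that need its machine.
Preemption lets us open holes in the wall. The next lemma says when there is
room for enough holes.

A \emph{system of windows} assigns to each operation $o$ a real interval
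$I_o=[a_o,b_o)$, in such a way that $b_o\le a_{o'}$ whenever $o'$ follows $o$ in
a job. The system has \emph{density at most} $\theta$ if, for every machine $M$
and every interval $J$,
\begin{equation}\label{eq:density}
  \sum_{o:\ M(o)=M,\ I_o\subseteq J} p_o\ \le\ \theta|J|.
\end{equation}
Multiplying all times by a factor divides the density by that factor.

\begin{lemma}[Holes]\label{lem:holes}
A system of windows in $[0,H]$ of density at most $1$ yields, in polynomial
time, a preemptive schedule of length at most $\lceil H\rceil$.
\end{lemma}

\begin{proof}
Replace $[a_o,b_o)$ by $[\lceil a_o\rceil,\lceil b_o\rceil)$. This keeps the
order within each job. Let $u\le v$ be integers, and consider the operations of
one machine with $u\le\lceil a_o\rceil$ and $\lceil b_o\rceil\le v$. Their old
windows lie in an interval of length less than $v-u+1$. Their total length is an
integer, so it is at most $v-u$. Hence the new windows also have density at
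most~$1$.

We apply Horn's theorem~\cite{Horn} to each machine separately. It says that
under~\eqref{eq:density} with $\theta=1$, every operation is completed inside
its window by the rule that always runs the available unfinished operation whose
window ends first. This rule switches only when a window opens or an operation
ends, so only at integer times. The order of the windows enforces the order
within each job.
\end{proof}

Condition~\eqref{eq:density} is much weaker than a pointwise bound on the load.
For example, give an operation of length $2^{i-1}$ the window $[0,2^{i+1})$, for
$i=1,\dots,n$, all on one machine. If each is spread evenly over its window, the
load near time $0$ is $n/4$. The density is nevertheless below $1/2$. What
matters is that an interval is charged only for windows no longer than itself.

\section{Outline of the proof}

\subsection{Renormalization}\label{sec:renorm}

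G\'acs organizes his proof around a sequence of models of one form, at
increasing scales. Three features of this organization have analogues here.
\begin{enumerate}
\item Each wall has a rank. Between two consecutive levels, the light walls are
dealt with, while the heavy ones belong to both levels.
\item An approximation lemma turns a path of the coarser model into a path of
the finer one, by moving it locally to holes in the light walls.
\item These moves use up part of the freedom in the slope of the path. The loss
is the size of a move divided by the distance between moves, and the losses have
a finite sum over all levels.
\end{enumerate}

In~\cite{Gacs} the last point holds because walls of high rank are improbable.
Our input is arbitrary, so we count instead: a job cannot contain many long
operations. The distance between moves is therefore not a fixed parameter of the
level. It varies along each job, according to the ranks that occur there.

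\subsection{Our case}

On the top level, every operation has a window of length $C$. If it is spread
evenly over this window, no machine has load above $1$ at any time. But the
windows of a job overlap heavily. On each lower level we keep either the left or
the right half of each window. An operation stops taking part when its window
has shrunk to about $K$ times its length, where $K$ is a parameter.

The halving has two costs. If an operation moves right and its successor does
not, they come closer, so a gap must have been reserved between them. The
halving also disturbs the loads of the machines. Making one common choice for a
long block of operations saves gaps, but gives a larger disturbance. We will
choose the blocks so that both costs are summable, and obtain the following.

\begin{lemma}[Main]\label{lem:main}
There is an absolute constant $B$ with the following property. Take an acyclic
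shop and a positive integer $K$ such that $Kp_o\le C$ for all $o$. Then one can
find, in polynomial time, a system of windows in $[0,C+14KD]$ of density at most
$1+B/K$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K=\max\bigl(1,\lfloor\sqrt{C/D}\rfloor\bigr)$. If $K=1$ then $Kp_o\le C$ is
clear, and otherwise $Kp_o\le\sqrt{CD}\le C$. Also $C/K\le2\sqrt{CD}$ and
$KD\le\sqrt{CD}+D$. Multiply the windows of Lemma~\ref{lem:main} by $1+B/K$ and
apply Lemma~\ref{lem:holes}. The resulting length is at most
\[
  (1+B/K)(C+14KD)+1=C+O\bigl(\sqrt{CD}+D\bigr).\qedhere
\]
\end{proof}

\subsection{The rest of the paper}

Section~\ref{sec:plans} defines plans and constructs the one on the top level.
Section~\ref{sec:balance} proves the balancing bound, and
Section~\ref{sec:approx} uses it to pass down one level.
Section~\ref{sec:main-proof} adds up the errors and proves Lemma~\ref{lem:main}.
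Theorem~\ref{thm:nonpre} is proved in Section~\ref{sec:nonpre}. A glossary
follows the references.

\section{Plans}\label{sec:plans}

\subsection{Scales, ranks and blocks}

Fix a shop and an integer $K$ as in Lemma~\ref{lem:main}. Let
\[
  h=\lceil\log_2C\rceil,\qquad \Delta_k=2^{k-h}C\quad(0\le k\le h).
\]
Then $\Delta_h=C$ and $\Delta_0\le1$. We will twice use the estimate
\begin{equation}\label{eq:five}
  \sum_{s\ge0}2^{-s/3}<5.
\end{equation}

\begin{definition}[Rank]
The \emph{rank} $r(o)$ is the least $r\ge0$ with $\Delta_r\ge Kp_o$. Thus
\begin{equation}\label{eq:rank}
  Kp_o\le\Delta_{r(o)}<2Kp_o.
\end{equation}
On level $k<h$, the operation $o$ is \emph{light} if $r(o)\le k$, and
\emph{heavy} otherwise. A light operation has \emph{weight}
\[
  w_k(o)=\bigl(\Delta_{r(o)}/\Delta_k\bigr)^{4/3}\le1.
\]
\end{definition}

\begin{definition}[Blocks and cuts]
For each $k<h$, divide the light operations of each job into \emph{$k$-blocks}
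of consecutive operations, scanning from the start of the job. End the current
block as soon as its total weight is at least $1$, or the next operation is
heavy, or the job ends. An operation is a \emph{$k$-cut} if it is last in its
$k$-block and is not last in its job.
\end{definition}

Every block has total weight less than $2$. The blocks depend only on the shop
and on $K$, and blocks of different levels need not be nested.

\subsection{The structure and its conditions}

A \emph{plan of level $k$} assigns to each operation $o$ a window
\[
  I_o=\bigl[a_o,\ a_o+\Delta_{\max(k,r(o))}\bigr)\subseteq[0,C+14KD],
\]
subject to the two conditions below. On a positive level the windows of a job
may overlap.

The first condition corresponds to the slope constraint of~\cite{Gacs}. It keeps
in reserve the gaps that the lower levels may use.

\begin{condition}[Spacing]\label{cond:spacing}
If $o'$ is the successor of $o$ in a job, then
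\[
  a_{o'}-a_o\ \ge\ \Delta_{r(o)}
  +\sum_{i<k:\ o\text{ is an $i$-cut}}\Delta_i .
\]
\end{condition}

The second condition treats each rank separately. Let $O_{M,r}$ be the set of
operations of machine $M$ with rank $r$, and let $C_{M,r}$ be their total
length. Their \emph{load} on an interval $J$ is
\[
  \mu_{M,r}(J)=\sum_{o\in O_{M,r}}p_o\,\frac{|I_o\cap J|}{|I_o|}.
\]
Let $A$ be the absolute constant of Lemma~\ref{lem:tents} below. For $r\le i$,
the error allowed on level $i$ is
\begin{equation}\label{eq:error}
  e_{i,r}(\lambda)=\frac{A}{2K}\,\Delta_i
  \Bigl(\frac{\Delta_r}{\Delta_i}\Bigr)^{1/3}
  \min\Bigl(1,\frac{\lambda}{\Delta_i}\Bigr)^{3/4}.
\end{equation}

\begin{condition}[Load]\label{cond:load}
For every machine $M$, rank $r$ and interval $J$,
\[
  \mu_{M,r}(J)\ \le\ \frac{C_{M,r}}{C}\,|J|
  +\sum_{i=\max(k,r)}^{h-1}e_{i,r}(|J|).
\]
\end{condition}

\subsection{The top level}

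\begin{lemma}[Base case]\label{lem:base}
There is a plan of level $h$.
\end{lemma}

\begin{proof}
Put $a_o=0$ for the first operation of each job, and define the other $a_o$ by
equality in Condition~\ref{cond:spacing}. All windows have length $C$, so
Condition~\ref{cond:load} holds. It remains to show $a_o\le14KD$.

Fix a job, and let $S=\sum_o\Delta_{r(o)}$, summed over its operations.
By~\eqref{eq:rank}, $S<2KD$. Every $a_o$ in this job is at most $S$ plus the sum
over $i$ of $\Delta_i$ times the number of $i$-cuts. There are two kinds of cut.

At most $\sum_{o:\,r(o)\le i}w_i(o)$ of the $i$-cuts end a block of weight at
least $1$. By~\eqref{eq:five}, the cuts of this kind contribute at most
\[
  \sum_o\ \sum_{i\ge r(o)}\Delta_iw_i(o)
  =\sum_o\Delta_{r(o)}\sum_{i\ge r(o)}2^{-(i-r(o))/3}\le5S.
\]
Every other $i$-cut is directly followed by an operation $o'$ with $r(o')>i$.
These cuts contribute at most
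\[
  \sum_{o'}\ \sum_{i<r(o')}\Delta_i\le S.
\]
Hence $a_o\le7S<14KD$.
\end{proof}

\section{Balancing bounds}\label{sec:balance}

We use the following result, formerly the Koml\'os conjecture. It is due to Guo,
Fang and Lu~\cite{GFL1}, and an elementary proof was given by Karingula and
Lovett~\cite{KL}. The algorithmic statement is from~\cite{GFL2}; we need it only
for the claims about running time.

\begin{proposition}[Koml\'os bound]\label{prop:komlos}
There is an absolute constant $\kappa\ge1$ such that, for all $N,m$ and all
$v_1,\dots,v_N\in\R^m$ with $\|v_j\|_2\le1$, there are signs
$\eps_j\in\{-1,1\}$ with $\|\sum_j\eps_jv_j\|_\infty\le\kappa$. For rational
vectors, such signs can be found in polynomial time.
\end{proposition}

We must balance functions of a real variable, and control their increments over
intervals of all lengths. For this we expand in the Faber--Schauder basis, which
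is the integrated Haar basis. Haar expansions have been used for interval
discrepancy before, for example in~\cite{BJSS}. Let
\[
  \Lambda(x)=\max\bigl(0,\,1-|x-1|\bigr)
\]
be the tent of height $1$ over $[0,2]$.

\begin{lemma}[Tents]\label{lem:tents}
Let $A=90\kappa$. Let real numbers $c_{j,\gamma}$ and $x_{j,\gamma}$ be given,
for $j=1,\dots,N$ and $\gamma$ in a finite set, with
$\sum_\gamma c_{j,\gamma}^2\le2$ for every $j$. Then there are signs $\eps_j$
such that each of the functions
\[
  g_\gamma(x)=\sum_j\eps_j\,c_{j,\gamma}\,\Lambda(x-x_{j,\gamma})
\]
satisfies $|g_\gamma(x)-g_\gamma(y)|\le A\min(1,|x-y|)^{3/4}$ for all real
$x,y$.
\end{lemma}

\begin{proof}
For a continuous function $g$ of compact support, put $\beta_{0,u}(g)=g(u)$ for
$u\in\Z$. For $n\ge1$ and $u$ an odd multiple of $2^{-n}$, put
\[
  \beta_{n,u}(g)=g(u)-\tfrac12\bigl(g(u-2^{-n})+g(u+2^{-n})\bigr).
\]

\emph{1. The coefficients of one tent.}
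Let $g$ be a translate of $\Lambda$. Its values at the integers are nonnegative
and add up to $1$, so $\sum_u\beta_{0,u}(g)^2\le1$. For $n\ge1$ we have
$|\beta_{n,u}(g)|\le2^{-n}$, since $g$ is $1$-Lipschitz. This coefficient
vanishes unless $(u-2^{-n},u+2^{-n})$ contains one of the three corners of $g$.
For fixed $n$ these intervals are disjoint, so at most three coefficients are
nonzero. Therefore
\begin{equation}\label{eq:nine}
  \sum_{n,u}\bigl(2^{3n/4}\beta_{n,u}(g)\bigr)^2
  \le1+3\sum_{n\ge1}2^{-n/2}<9.
\end{equation}

\emph{2. The choice of signs.}
Let $n_0=4\lceil\log_22N\rceil$. Let $v_j$ be the vector with coordinates
\[
  2^{3n/4}\,c_{j,\gamma}\,\beta_{n,u}\bigl(\Lambda(\cdot-x_{j,\gamma})\bigr),
\]
indexed by the triples $(\gamma,n,u)$ with $n\le n_0$. Only finitely many are
nonzero, and $\|v_j\|_2^2\le18<25$ by~\eqref{eq:nine}.
Proposition~\ref{prop:komlos} gives signs for which
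\begin{equation}\label{eq:coeff}
  |\beta_{n,u}(g_\gamma)|\le5\kappa\,2^{-3n/4}
\end{equation}
whenever $n\le n_0$. For $n>n_0$ the same bound holds with any signs, because
$|c_{j,\gamma}|\le2$ gives $|\beta_{n,u}(g_\gamma)|\le2N2^{-n}\le2^{-3n/4}$.

\emph{3. From coefficients to increments.}
Fix $\gamma$. Let $G_n$ be the piecewise linear interpolation of $g_\gamma$ on
$2^{-n}\Z$, and let $G_{-1}=0$. Then $g_\gamma=\sum_{n\ge0}(G_n-G_{n-1})$. The
$n$th summand is linear between consecutive points of $2^{-n}\Z$, and its value
at each such point is either $0$ or a coefficient $\beta_{n,u}(g_\gamma)$. With
$\delta=|x-y|$, inequality~\eqref{eq:coeff} thus gives
\[
  |g_\gamma(x)-g_\gamma(y)|\le10\kappa\sum_{n\ge0}2^{-3n/4}\min(1,2^n\delta).
\]
If $\delta>1$, the sum is less than $3$. If $0<\delta\le1$, split it at
$2^n\delta=1$ into two geometric series. It is then at most
\[
  \delta^{3/4}\Bigl(\frac1{1-2^{-1/4}}+\frac1{1-2^{-3/4}}\Bigr)<9\,\delta^{3/4}.
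  \qedhere
\]
\end{proof}

\section{The approximation lemma}\label{sec:approx}

This is the only step of the construction that uses acyclicity.

\begin{lemma}[Approximation]\label{lem:approx}
Let $0\le k<h$. Every plan of level $k+1$ can be refined to a plan of level $k$.
\end{lemma}

\begin{proof}
Let the given windows start at the points $a_o$. The operations that are heavy
on level $k$ keep their windows. The window of a light operation has length
$2\Delta_k$. We will choose a sign $\eps_j$ for each $k$-block $j$. All
operations of the block keep the left half of their window if $\eps_j=1$, and
the right half if $\eps_j=-1$. The new windows have the required lengths and lie
inside the old ones.

\emph{1. Spacing holds for any signs.}
Each starting point stays or moves right by $\Delta_k$. Let $o'$ be the
successor of $o$. The difference $a_{o'}-a_o$ decreases only if $o$ moves and
$o'$ does not. In that case $o$ is light and $o'$ is outside its block, so $o$
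is a $k$-cut. The right-hand side of Condition~\ref{cond:spacing} then also
decreases by $\Delta_k$ as we pass from level $k+1$ to level $k$.

\emph{2. The change of load is a sum of tents.}
Let $o$ be a light operation in block $j$. Its load on $(-\infty,t]$ used to
rise linearly from $0$ to $p_o$ across $[a_o,a_o+2\Delta_k]$. Now it makes the
same rise across one half of this interval. The new value minus the old one is
\begin{equation}\label{eq:change}
  \eps_j\,\frac{p_o}2\,\Lambda\Bigl(\frac{t-a_o}{\Delta_k}\Bigr).
\end{equation}

\emph{3. The choice of signs.}
We apply Lemma~\ref{lem:tents}, with $j$ running over the $k$-blocks of all
jobs, and $\gamma$ over the pairs $(M,r)$ with $r\le k$. Since the shop is
acyclic, block $j$ contains at most one operation $o$ of $O_{M,r}$. If it
contains one, put
\[
  c_{j,\gamma}=\frac{Kp_o}{\Delta_k}
     \Bigl(\frac{\Delta_k}{\Delta_r}\Bigr)^{1/3},
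  \qquad x_{j,\gamma}=\frac{a_o}{\Delta_k}.
\]
Otherwise put $c_{j,\gamma}=x_{j,\gamma}=0$. By~\eqref{eq:rank}, in the first
case $c_{j,\gamma}^2\le(\Delta_r/\Delta_k)^{4/3}=w_k(o)$. A block has weight
less than $2$, so the lemma applies. We take the signs it provides.

\emph{4. The load condition.}
Let $r\le k$ and $\gamma=(M,r)$. By~\eqref{eq:change}, the load
$\mu_{M,r}((-\infty,t])$ changes by
\[
  \frac{\Delta_k}{2K}\Bigl(\frac{\Delta_r}{\Delta_k}\Bigr)^{1/3}
  g_\gamma(t/\Delta_k).
\]
Take the difference of this expression at the two ends of an interval $J$. By
Lemma~\ref{lem:tents}, the load $\mu_{M,r}(J)$ changes by at most
$e_{k,r}(|J|)$. This is the new term in Condition~\ref{cond:load}. For $r>k$,
neither side of that condition changes.
\end{proof}

\section{Proof of Lemma~\ref{lem:main} (Main)}\label{sec:main-proof}

Lemmas~\ref{lem:base} and~\ref{lem:approx} give a plan of level $0$. In it,
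$I_o$ has length $\Delta_{r(o)}$, so Condition~\ref{cond:spacing} says that the
$I_o$ form a system of windows. They lie in $[0,C+14KD]$.

We bound the density. Fix a machine $M$ and an interval $J$ of length $\lambda$.
An operation with $I_o\subseteq J$ has $\Delta_{r(o)}\le\lambda$, and contributes
its whole length to the load on $J$. Since $\sum_rC_{M,r}\le C$,
Condition~\ref{cond:load} gives
\begin{equation}\label{eq:sum}
  \sum_{o:\ M(o)=M,\ I_o\subseteq J}p_o
  \ \le\sum_{r:\ \Delta_r\le\lambda}\mu_{M,r}(J)
  \ \le\ \lambda+\sum_{i=0}^{h-1}\ \sum_{r\le i:\ \Delta_r\le\lambda}
        e_{i,r}(\lambda).
\end{equation}
For fixed $i$, estimate~\eqref{eq:five} shows
\[
  \sum_{r\le i:\ \Delta_r\le\lambda}\Bigl(\frac{\Delta_r}{\Delta_i}\Bigr)^{1/3}
  \le5\min\Bigl(1,\frac\lambda{\Delta_i}\Bigr)^{1/3}.
\]
As $\frac13+\frac34=1+\frac1{12}$, the double sum in~\eqref{eq:sum} is at most
\[
  \frac{5A}{2K}\Biggl(\ \sum_{i:\ \Delta_i\le\lambda}\Delta_i
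  +\lambda\sum_{i:\ \Delta_i>\lambda}
     \Bigl(\frac\lambda{\Delta_i}\Bigr)^{1/12}\Biggr)
  \le\frac{5A}{2K}\,(2\lambda+18\lambda).
\]
The density is therefore at most $1+B/K$, with $B=50A$.

It remains to check the running time. There are $h=O(\log 2C)$ levels. Each
calls Proposition~\ref{prop:komlos} once, with at most one vector per operation
and logarithmically many nonzero coordinates per operation. The starting points
are integer multiples of $\Delta_0$. The only irrational numbers are the
fractional powers of $2$ in the weights and in the scaling of the coordinates.
Round each of these down to an integer power of $2$. This creates no more cuts
than Lemma~\ref{lem:base} allows for, leaves the true weight of each block below
$4$, and changes the scaling of each coordinate by a bounded factor. So it
affects only the values of $A$ and $B$. \qed

\section{Walls without holes}\label{sec:nonpre}

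We now prove Theorem~\ref{thm:nonpre}. Without preemption the costs of the
levels are no longer summable: in the worst case each level costs a constant
multiple of $L$.

\subsection{The upper bounds}

Round each length up to a power of $2$. This at most doubles $C$, $D$ and $P$,
and a schedule for the longer operations gives one for the original ones. Apply
Lemma~\ref{lem:main} with $K=1$, and multiply all times by $3(1+B)$. We obtain
windows in $[0,H]$, with $H=O(L)$, of density at most $1/3$.

For a power $p$ of $2$, call the intervals $[up,(u+1)p)$ with $u\in\Z$ the
\emph{$p$-slots}.

\begin{lemma}\label{lem:slots}
Each operation $o$ can be given a $p_o$-slot inside its window, so that
operations with the same machine and the same length get different slots.
\end{lemma}

\begin{proof}
Fix a machine and a length $p$. Each of the windows concerned has length at
least $3p$, so the $p$-slots inside it form a nonempty run of consecutive slots.
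Suppose that the runs of $n'$ operations lie within $n\ge1$ consecutive slots.
Then their windows lie in an interval of length $(n+2)p$, so
$n'\le(n+2)/3\le n$. Any union of runs splits into maximal stretches of
consecutive slots, and each run lies in one stretch. Hence Hall's condition
holds.
\end{proof}

If the length depends only on the machine, these slots already form a schedule.
This proves part (b).

For part (a) we separate the different lengths, as in~\cite{SSW}. List all
$p$-slots contained in $[0,H]$, for $p=1,2,4,\dots,P$, in the order of their left
ends, breaking ties arbitrarily. Lay them end to end in this order, and run each
operation in the new position of its slot. The total length is at most
$H(1+\log_2P)$. Different operations of one machine have different slots, so
they do not overlap. The slots of one job were disjoint and in the right order,
and the list keeps that order. This proves part (a). The slots can be assigned
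greedily, by earliest deadline, and their new positions have a closed formula,
so both constructions take polynomial time.

\subsection{The lower bound}

As in~\cite{FS,MS}, jobs of different frequencies obstruct one another through
very short operations. We choose the machines of the short operations at random.
This lets consecutive frequencies differ by a factor of only $2$, which removes
the factor $\log\log L$.

Let $d\ge2$, and put
\[
  q=4d^2,\qquad N=q2^d,\qquad U=dN,\qquad \ell_f=2^{-f}U\quad(f=1,\dots,d).
\]
For each \emph{class} $f=1,\dots,d$ there are $N$ machines and $N$ jobs, both
numbered modulo $N$. Job $i$ of class $f$ has $2^f$ \emph{long} operations of
length $\ell_f$, on the machines $i+1,\dots,i+2^f$ of class $f$. Between two
consecutive long operations it has a \emph{passage}, consisting of $q$ unit
operations on machines of each class $e<f$. For each job of class $f$ and each
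$e<f$, the machines of these $q(2^f-1)\le N$ unit operations form a uniformly
random sequence of distinct machines of class $e$. The sequences are independent.

The shop is acyclic. A job has length at most $U+2^ddq=2U$. A machine has total
length $U$ in long operations, and at most one unit operation from each of the
$dN=U$ jobs. Hence
\begin{equation}\label{eq:U}
  U\le L\le2U=8d^32^d\le2^{4d}.
\end{equation}

\begin{lemma}\label{lem:mixing}
With positive probability, the following holds for all $e<f$ and every set $Z$
of at least $N/d$ machines of class $e$. Fewer than $N/d$ jobs of class $f$ have
a passage that avoids $Z$.
\end{lemma}

\begin{proof}
A given passage avoids $Z$ with probability at most $(1-1/d)^q\le\exp(-4d)$. So
a given job has such a passage with probability at most $(2\exp(-4))^d$. For a
given set of at least $N/d$ jobs, the probability that all of them do is at most
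$(2\exp(-4))^N$. There are at most $d^24^N$ choices of $e$, $f$, $Z$ and the set
of jobs. Finally, $d^2(8\exp(-4))^N<d^26^{-N}<1$.
\end{proof}

Fix a shop with this property, and a non-preemptive schedule of length $T$.
Divide time into \emph{$f$-cells} $[u\ell_f/2,(u+1)\ell_f/2)$, $u=0,1,\dots$. The
cells of different classes are nested or disjoint. A machine of class $f$ is
\emph{blocked} in an $f$-cell if one of its long operations runs throughout the
cell. Let $b_f(t)$ be the fraction of the machines of class $f$ that are blocked
in the $f$-cell containing $t$. This function vanishes after time $T$. Each of
the $N2^f$ long operations of class $f$ covers a whole $f$-cell, so
\begin{equation}\label{eq:lower}
  \int_0^Tb_f(t)\,dt\ \ge\ U/2 .
\end{equation}

Call an $f$-cell \emph{closed} if $b_f\ge1/d$ on it. The maximal closed cells,
taken over all classes, are disjoint and lie in $[0,T]$. Outside them we have
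$\sum_fb_f\le1$.

Let $Q$ be a maximal closed cell, of class $e$, and let $Z$ be the set of
machines of class $e$ blocked in it. On $Q$ we have $b_e\le1$. By maximality we
also have $b_f<1/d$ on $Q$ for every $f<e$.

Now let $f>e$. Suppose that two long operations of a job of class $f$ both run
during part of $Q$. Then a whole passage of this job is executed inside $Q$, and
that passage must avoid $Z$. By Lemma~\ref{lem:mixing}, this happens for fewer
than $N/d$ jobs. Each of them spends time at most $|Q|$ on long operations inside
$Q$. Each of the other jobs of class $f$ spends at most
$\ell_f=2^{1-(f-e)}|Q|$. A blocked machine is running a long operation, so
\[
  \int_Qb_f(t)\,dt\ \le\ \Bigl(\frac1d+2^{1-(f-e)}\Bigr)|Q|.
\]

Adding up all classes gives $\int_Q\sum_fb_f\le(1+1+2)|Q|$. Hence
$\int_0^T\sum_fb_f\le4T$. With~\eqref{eq:lower} and~\eqref{eq:U}, this yields
\[
  T\ \ge\ \frac{dU}8\ \ge\ \frac{dL}{16}\ \ge\ \frac{L\log_2L}{64},
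\]
and part (c) is proved. \qed

\section{Conclusions}

Theorems~\ref{thm:main} and~\ref{thm:nonpre} together show that, in the worst
case, preemption shortens the optimal schedule of an acyclic shop by a factor
$\Theta(\log L)$.

A bounded number of returns to a machine does no harm. If each job uses each
machine at most $v$ times, then a block contributes at most $v$ tents to each
function $g_\gamma$. By the Cauchy--Schwarz inequality, the vectors in
Lemma~\ref{lem:tents} become longer by a factor of at most $\sqrt v$. With
$K=1$, the same proof gives a preemptive schedule of length $O(\sqrt v\,L)$.
Whether $O(L)$ is enough for unrestricted $v$ remains open. A job that keeps
returning to one machine acts there like a long operation, but opening a hole in
it also displaces its operations on other machines.

We do not know whether the term $\sqrt{CD}$ in Theorem~\ref{thm:main} is needed.
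Also, the shop of Section~\ref{sec:nonpre} is not a flow shop. For
non-preemptive flow shops, the worst case lies between the bound
$\Omega(L\log L/\log\log L)$ of~\cite{MS} and our $O(L\log L)$.

\begin{thebibliography}{99}

\bibitem{BJSS} N.~Bansal, H.~Jiang, S.~Singla and M.~Sinha.
Online vector balancing and geometric discrepancy. In \emph{Proc.\ STOC}, 2020.

\bibitem{BKS} N.~Bansal, T.~Kimbrel and M.~Sviridenko.
Job shop scheduling with unit processing times.
\emph{Math.\ Oper.\ Res.} 31 (2006), 381--389.

\bibitem{BRS} N.~Bansal, L.~Rohwedder and O.~Svensson.
Flow time scheduling and prefix Beck--Fiala. In \emph{Proc.\ STOC}, 2022.

\bibitem{FS} U.~Feige and C.~Scheideler.
Improved bounds for acyclic job shop scheduling.
\emph{Combinatorica} 22 (2002), 361--399. Preliminary version in
\emph{Proc.\ STOC}, 1998.

\bibitem{Gacs} P.~G\'acs. Clairvoyant scheduling of random walks.
\emph{Random Structures Algorithms} 39 (2011), 413--485. arXiv:math/0109152.

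\bibitem{GPSS} L.~A. Goldberg, M.~Paterson, A.~Srinivasan and E.~Sweedyk.
Better approximation guarantees for job-shop scheduling.
\emph{SIAM J. Discrete Math.} 14 (2001), 67--92.

\bibitem{GFL1} S.~Guo, E.~X. Fang and J.~Lu.
Vector balancing via directional total variation. Preprint, 2026.

\bibitem{GFL2} S.~Guo, E.~X. Fang and J.~Lu.
Vector balancing in polynomial time. arXiv:2609.23540, 2026.

\bibitem{Horn} W.~A. Horn. Some simple scheduling algorithms.
\emph{Naval Res.\ Logist.\ Quart.} 21 (1974), 177--185.

\bibitem{KL} S.~R. Karingula and S.~Lovett.
An elementary proof of the Koml\'os conjecture. arXiv:2609.20979, 2026.

\bibitem{LMR} F.~T. Leighton, B.~M. Maggs and S.~B. Rao.
Packet routing and job-shop scheduling in
$O(\text{congestion}+\text{dilation})$ steps.
\emph{Combinatorica} 14 (1994), 167--186.

\bibitem{MS} M.~Mastrolilli and O.~Svensson.
Hardness of approximating flow and job shop scheduling problems.
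\emph{J. ACM} 58 (2011), no.~5.

\bibitem{Rothvoss} T.~Rothvo\ss.
A simpler proof for $O(\text{congestion}+\text{dilation})$ packet routing.
In \emph{Proc.\ IPCO}, 2013.

\bibitem{SW} P.~Schuurman and G.~J. Woeginger.
Polynomial time approximation algorithms for machine scheduling: ten open
problems. \emph{J. Scheduling} 2 (1999), 203--213.

\bibitem{SSW} D.~B. Shmoys, C.~Stein and J.~Wein.
Improved approximation algorithms for shop scheduling problems.
\emph{SIAM J. Comput.} 23 (1994), 617--632.

\end{thebibliography}

\section*{Glossary}

\subsection*{Concepts}
\begin{description}
\item[Block] Consecutive light operations of a job that receive the same delay
on a given level.
\item[Cut] The last operation of a block, unless it ends the job. A gap is
reserved after it.
\item[Density] The quantity in~\eqref{eq:density}. It counts only the windows
that lie entirely inside the test interval.
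\item[Light, heavy] Of rank at most $k$, respectively above $k$, on level $k$.
\item[Load] The work that falls in an interval when each operation is spread
evenly over its window.
\item[Plan] An assignment of windows that satisfies
Conditions~\ref{cond:spacing} and~\ref{cond:load}.
\item[Rank] The level at which the window of an operation reaches its final
length.
\end{description}

\subsection*{Symbols}
\begin{description}
\item[$C$, $D$, $L$, $P$] Congestion, dilation, their maximum, and the largest
length of an operation.
\item[$K$] The ratio of window length to operation length in the plan of level
$0$, up to a factor of $2$.
\item[$\Delta_k$, $h$] The scale of level $k$, and the top level;
$\Delta_h=C$.
\item[$w_k(o)$] The weight $(\Delta_{r(o)}/\Delta_k)^{4/3}$ used to form blocks.
\item[$e_{i,r}$] The error that level $i$ may add to the load of rank $r$;
see~\eqref{eq:error}.
\item[$\kappa$, $A$, $B$] The absolute constants of
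Proposition~\ref{prop:komlos}, Lemma~\ref{lem:tents} and Lemma~\ref{lem:main}.
\end{description}

\end{document}
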